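# Divergence of eigenfunction expansions for Schrödinger operators in dimension three and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** In dimensions one and two, the eigenfunction expansion of $-\Delta+V$ with bounded complex $V$ converges once its terms are suitably grouped. We show that this fails in every dimension $d\ge3$, for smooth $V$ and for every ordering and grouping. The partial sums can have norm $\exp(E^{d/2-1-o(1)})$ at every large energy $E$. Hence the classical order $d/2-1$ of Abel–Lidskii summability is sharp, and equiconvergence with the free expansion fails between every pair of Lebesgue spaces.

## 1. Introduction

Let $M$ be a closed Riemannian manifold, or a bounded domain with Dirichlet conditions, of dimension $d$. Put $H=-\Delta$ and $L=H+V$, where $V$ is bounded and complex-valued. For a finite set $F\subset\sigma(L)$, let $P_F$ be the Riesz projection. Let $S_E$ be the Riesz projection for the eigenvalues with real part at most $E$, and let $S_E^0$ be its analogue for $H$.

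We say that the root functions of $L$ form a *basis with parentheses* if $L^2(M)$ has a Schauder decomposition into finite-dimensional $L$-invariant subspaces. This allows any ordering, and any grouping that does not cut a Jordan chain.

Djakov and Mityagin [DM1] proved that $S_E-S_E^0\to0$ between suitable Lebesgue spaces when $d=1$, with $E$ running through the spectral gaps. They pointed to the multidimensional problem. There the first question is whether the expansion converges at all. The best known results are as follows.

* The root functions are always complete (Keldysh).
* For $d\le2$ they form an unconditional basis with parentheses (Markus and Matsaev, see [Mar, Theorem 6.12]).
* For $d\ge3$ the expansion is Abel–Lidskii summable of every order $\alpha>d/2-1$ (Lidskii, Katsnelson, Agranovich, see [A, S]). That is, $e^{-t(L+c)^\alpha}S_{E_j}f$ converges along some sequence $E_j\to\infty$, and the limit tends to $f$ as $t\downarrow0$.
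* For $d\ge3$, convergence is known under gap conditions on $\sigma(H)$ [S, MoS], for example on round spheres [MS].

The known divergent examples either are far from self-adjoint [AM] or become convergent once parentheses are inserted [DM2]. To my knowledge, it was not known whether a bounded potential can destroy the basis property with parentheses.

**Theorem A.** *For every $d\ge3$ there are a closed Riemannian $d$-manifold $M$ and $V\in C^\infty(M)$ such that $\sigma(L)=\sigma(H)$ and:*

1. *the root functions of $L$ do not form a basis with parentheses;*
2. *for every $\varepsilon>0$ and all sufficiently large $E$,*
$$\|S_E\|\ge\exp(E^{d/2-1-\varepsilon}).$$

*For $d=3$, $M$ is diffeomorphic to $S^3$. For $d\ge4$, $M$ is locally isometric to $S^2\times\mathbb R^{d-2}$ and $V$ is real-analytic. On the standard $S^2\times\mathbb T^{d-2}$, $d\ge4$, the same $V$ satisfies $\|P_F\|\ge\exp((\max F)^{d/2-1-\varepsilon})$ for every finite $F$ with $\max F$ large.*

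**Corollary B.** *For these operators:*

1. *$\|S_E-S_E^0\|_{L^p\to L^q}\to\infty$ as $E\to\infty$, for all $1\le p,q\le\infty$.*
2. *$\|e^{-t(L+1)^\alpha}S_E\|\to\infty$ for all $t>0$ and $0<\alpha<d/2-1$. Thus the Abel–Lidskii threshold is sharp in every dimension $d\ge3$.*
3. *For $d\ge5$, Fourier's method fails for the heat equation: given $t>0$ and any $E_j\to\infty$, the sequence $e^{-tL}S_{E_j}f$ diverges for some $f\in L^2$.*

In higher dimensions, neither curvature nor a large potential is needed.

**Theorem C.** *For $d\ge7$ there is a rectangular flat torus, and for $d\ge9$ a bounded convex domain in $\mathbb R^d$, with the following property. Every $C^\infty$-neighbourhood of $0$ contains a potential whose root functions do not form a basis with parentheses.*

I do not settle the case of Euclidean domains with $3\le d\le8$.

We use triangular potentials, which leave the spectrum unchanged. These go back to Lidskii (see [Mak]), Gasymov, and Guillemin–Uribe [GU]. One part of the potential creates long Jordan blocks. A second part, random as in [HS], couples blocks at neighbouring energies. The main difficulty is to exclude all sets $F$ at once.

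## 2. Four lemmas

Suppose a product of two tori acts isometrically on $M$, so that $L^2=\bigoplus\mathcal H_{k,m}$ splits into weight spaces. Put $\mathcal H_k=\bigoplus_m\mathcal H_{k,m}$. Fix translation-invariant total orders for $k$ and for $m$, and order the pairs $(k,m)$ lexicographically. Call $V$ *triangular* if it contains only positive weights.

For an order interval $J$, let $L_J$ be the compression of $L$ to the weights in $J$. Write $R(z)=(z-L)^{-1}$. For triangular $V$:

* $L_J$ has the same eigenvalues and algebraic multiplicities as $H_J$;
* $R(z)$ never lowers the weight, and its compression to $J$ is $(z-L_J)^{-1}$.

Indeed, compressing $V$ by finite-rank spectral projections of $H$ reduces these statements to triangular matrices. The resulting operators converge to $L$ in the norm resolvent sense.

Throughout, $s_1\ge s_2$ denote the two largest singular values of the resolvent under discussion.

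**Lemma 1.** *Let $V$ be triangular, $B\ge\max(1,\|V\|_\infty)$, and $0<\delta\le\min(1,\operatorname{dist}(z,\sigma(H)))$. Suppose $H$ has at most $r$ eigenvalues within $2B$ of $z$, counted with multiplicity. Then $s_1$ and $s_1s_2$ are at most $(50B/\delta)^r$. The same holds for compressions.*

*Proof.* Move these eigenvalues to $z-2B$, obtaining a normal operator $\tilde H$. Then $\tilde R=(z-\tilde H-V)^{-1}$ has norm at most $1/B$. We have $R=(1-T)^{-1}\tilde R$, where $T=\tilde R(H-\tilde H)$ has rank at most $r$ and norm at most $4$. Triangularity gives $|\det(1-T)|\ge(\delta/2B)^r$. At most $2r$ singular values of $1-T$ differ from $1$, and none exceeds $5$. ∎

**Lemma 2.** *If $X,Y$ commute with a compact operator $R$ and $XY=0$, then*
$$\|RX\|\,\|RY\|\le4\|X\|\,\|Y\|\,s_1s_2.$$

*Proof.* Write $R=s_1\langle\cdot,v\rangle u+R'$ with unit vectors $u,v$ and $\|R'\|=s_2$. Since $XRY=0$, we have $s_1\|Xu\|\|Y^*v\|\le\|X\|\|Y\|s_2$. Now multiply the bounds $\|XR\|\le s_1\|Xu\|+\|X\|s_2$ and $\|RY\|\le s_1\|Y^*v\|+\|Y\|s_2$. ∎

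Our potentials have the form
$$V=V_0+W,\qquad W=\sum_j\omega_jw_j.$$
Here $V_0$ has only weights $(0,m)$ with $m>0$. Each $w_j$ has a single positive $k$-weight, and $\sum\|w_j\|_\infty<\infty$. The $\omega_j$ are independent standard complex Gaussians. The compression $L_k$ to $\mathcal H_k$ does not depend on $W$.

**Lemma 3.** *Suppose every $L_k$ has geometrically simple eigenvalues. Suppose also that $\langle Wu,v\rangle$ is a nonconstant random variable whenever $k<k'$ and $u,v$ are eigenvectors of $L_k,L_{k'}^*$ for the same eigenvalue. Then almost surely $L$ has geometrically simple eigenvalues. This remains true if a deterministic term with positive $k$-weights is added to $W$.*

*Proof.* Let $\mu$ be an eigenvalue of $L_k$ exactly for $k=k_1<\dots<k_r$, with eigenvectors $u_j$ and adjoint eigenvectors $v_j$. A solution of $Lf=\mu f$ vanishes below $k_1$.

Suppose it vanishes below $k_j$, where $j<r$. Its component at $k_j$ is then $cu_j$. Its component on the open interval $J=(k_j,k_{j+1})$ is $cy$, where $y=(\mu-L_J)^{-1}(Wu_j)_J$. The equation at $k_{j+1}$ gives
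$$c\big(\langle Wu_j,v_{j+1}\rangle+\langle Wy,v_{j+1}\rangle\big)=0.$$
The first term is a nondegenerate Gaussian. The second involves only weights smaller than $k_{j+1}-k_j$, so it is independent of the first. Hence $c=0$ almost surely. By induction, $f$ is determined by its component at $k_r$, a multiple of $u_r$. ∎

The partial-sum projections of a basis with parentheses are uniformly bounded and commute with $R(z)$. An idempotent commuting with a single Jordan block is $0$ or $1$. This gives the following criterion.

> **(∗)** Suppose the eigenvalues of $L$ are geometrically simple. If there is a basis with parentheses, then there are finite sets $F_1\subset F_2\subset\cdots$ exhausting $\sigma(L)$ with $\sup_j\|P_{F_j}\|<\infty$.

The next lemma treats all $F$ simultaneously, without a union bound.

**Lemma 4.** *Let $k<k'$. Let $u\in\mathcal H_k$ and $v\in\mathcal H_{k'}$ be nonrandom unit vectors such that, for some $z$,*
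$$\|(L_k-z)u\|\le\eta,\qquad\|(L_{k'}-z)^*v\|\le\eta.$$
*Let $K\ge1$ and $\eta'\ge0$. Suppose some $w=w_j$ satisfies $\|w\|_\infty\le1$ and $|\langle wu,v\rangle|\ge\sigma>0$, where $\sigma\ge16K\eta'$. Consider the event that some $P=P_F$ with $\|P\|\le K$ has diagonal blocks satisfying*
$$\|P_ku-eu\|\le\eta',\qquad\|P_{k'}^*v-(1-e)v\|\le\eta'$$
*for some $e\in\{0,1\}$. Its probability is at most $128(K^2\eta/\sigma)^2$.*

*Proof.* Fix $e$ and all variables except $\omega=\omega_j$. Compress everything to $[k,k']$, where $w$ has only the corner block $\mathcal H_k\to\mathcal H_{k'}$.

Suppose $P=P_F(\omega)$ and $P'=P_{F'}(\omega')$ both qualify. On every proper subinterval they compress to Riesz projections of the same operator. So $Z=[P,P']$ has only a corner block, and
$$|\langle[L(\omega),Z]u,v\rangle|\le2\eta\|Z\|\le4K^2\eta.$$
On the other hand, $[L(\omega),Z]=(\omega-\omega')[P,[w,P']]$. The corner block of this double commutator is
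$$P_{k'}wP'_k-P_{k'}P'_{k'}w-wP'_kP_k+P'_{k'}wP_k.$$
Its matrix element between $u$ and $v$ differs from $-\langle wu,v\rangle$ by at most $8K\eta'$. Therefore $|\omega-\omega'|\le8K^2\eta/\sigma$. A disc of radius $r$ has Gaussian measure at most $r^2$, and there are two choices of $e$. ∎

## 3. Theorem A in dimension three

### The construction

On $S^3$, with $0\le x\le\pi/2$, consider the metrics
$$dx^2+\cos^2x\,d\phi^2+f(x)^2d\theta^2,$$
and put $\zeta=\cos x\,e^{i\phi}$. The weights $k,m$ are the frequencies in $\theta,\phi$.

The *model* has $f=\sin x/\sqrt2$ and is conical along $x=0$. Our smooth manifold $M$ has $f=\sin x$ near $0$, $f=\sin x/\sqrt2$ for $x\ge x_1$, and $0<f\le\sin x$ in between.

We will choose large constants $N$ and $\tau$, and then a small $x_1$. The constants $c,C,C_0,C_1$ do not depend on these choices.

Put
$$V_0=\tau\zeta^2+U,\qquad U=\sum_{p>q\ge0}\omega_{pq}e^{-(p+q)^2}\zeta^p\bar\zeta^q.$$
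On each $\mathcal H_{k,m}$, $H$ is a Sturm–Liouville operator with simple spectrum. By the Weierstrass theorem, Lemma 3 applies in each $\mathcal H_k$ with $m$ in place of $k$. So we may fix $U$ with $\|U\|_\infty\le1$ such that every $L_k$ has geometrically simple eigenvalues.

Let $0\le\chi_0\le1$ be smooth, zero for $x\le1/2$ and one for $x\ge1$. Put
$$W=\sum_{\xi\ge1,\ p,q\ge0}\omega_{\xi pq}\,e^{-\xi-p-q}\chi_0(x)\zeta^p\bar\zeta^qe^{i\xi\theta}.$$
This is almost surely smooth. Eigenfunctions of $L_k$ and $L_k^*$ are analytic and not identically zero in $x>x_1$. Hence Lemma 3 applies to $L$.

### Step 1: the spectrum of the model

Let $k>0$ and $\gamma=\sqrt2\,k$. The model has an orthonormal eigenbasis $y_{pq}$, $p,q\ge0$, of $\mathcal H_k$. Here $y_{pq}$ is $\sin^\gamma x\,e^{ik\theta}$ times a disc polynomial in $\zeta,\bar\zeta$ of degree $p+q$ and weight $m=p-q$ (see [Wü]). With $\nu=p+q+\gamma+1$, its eigenvalue is $\nu^2-1$, and
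$$\zeta y_{pq}=\sqrt{\tfrac{(p+1)(p+\gamma+1)}{\nu(\nu+1)}}\;y_{p+1,q}+\sqrt{\tfrac{q(q+\gamma)}{\nu(\nu-1)}}\;y_{p,q-1}.\tag{1}$$

Let $a$ be a large integer and $\lambda=\sqrt a$. Any $r$ consecutive multiples of $\sqrt2$ are $C/r$-dense modulo one. So there are integers $k=k_a$ and $l$ with
$$|(l+\gamma+1)^2-1-a|\le C_0,$$
where $\gamma/\lambda\in[0.3,0.4]$ for even $a$ and $\gamma/\lambda\in[0.5,0.6]$ for odd $a$. In particular $k_a\ne k_{a+1}$, $k\ge\lambda/5$, and $0.39\lambda\le l\le\lambda$.

### Step 2: comparison with the model

Let $\mathcal L,\mathcal L'$ be the operators $-\Delta+V_0$ on $\mathcal H_k$ for the two metrics, in either order. Let $\chi$ be a cutoff that is zero for $x\le x_1$ and one for $x\ge2x_1$. If $x_1$ is small in terms of $N$, then for large $a$ and $|z|\le2a$,
$$\|u-\chi u\|+\|(\mathcal L'-z)\chi u\|\le C_{x_1}\big(\|(\mathcal L-z)u\|+e^{-N\lambda}\|u\|\big).\tag{2}$$
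The same holds with $V_0$ replaced by $0$ or $\bar V_0$.

This is an Agmon estimate. Put $\psi=\min(1,(2x_1/x)^{k/2})$ for $x\le1/20$, and continue it by the constant $\psi_0=(40x_1)^{k/2}$. For $x\le1/20$ we have $k^2/f^2-|\psi'/\psi|^2\ge12\lambda^2$. Integration by parts gives
$$\operatorname{Re}\langle(\mathcal L-z)u,\psi^2u\rangle\ge\|\partial_x(\psi u)\|^2+\|\psi u\|^2-C\lambda^2\psi_0^2\|u\|^2.$$
This bounds $u$ and $\partial_xu$ on $\{x\le2x_1\}$ and proves (2).

Apply (2) with zero potential, in both directions and for each $m$. It shows that $H|_{\mathcal H_k}$ has exactly $l+1$ eigenvalues within $\lambda/2$ of $a$. They lie within $C_0+1$ of $a$. Their normalized eigenfunctions are $e_p=\chi y_{p,l-p}+o(1)$, uniformly for $0\le p\le l$.

### Step 3: one singular value dominates

Let $z\in[a-1,a+1]+i$ and $R=(z-L_k)^{-1}$. Lemma 1 gives $s_1s_2\le(C\tau)^{l+1}$.

For a lower bound, compress to the smallest $m$-interval containing the weights of the $e_p$ with $0.1l\le p\le0.9l$. Let $r\ge0.8l-1$ be the number of these vectors. Let $\mathcal M$ be the Schur complement of the compressed $z-L_k$ onto their span.

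The matrix $\mathcal M$ is triangular with diagonal entries $O(1)$, so $|\det\mathcal M|\le C^r$. It differs from the compression of $-\tau\zeta^2$ by $O(1)+O(\tau^2/\lambda)$. By (1), that compression is a weighted shift whose weights have modulus at least $c\tau$. So $r-1$ singular values of $\mathcal M$ are at least $c\tau$. Since $\mathcal M^{-1}$ is a compression of $R$, we get $s_1\ge(c\tau)^{r-1}C^{-r}$.

As $0.6l\ge0.23\lambda$, these bounds give, for large $\tau$,
$$\max(1/s_1,\ s_2/s_1)\le\eta:=\tau^{-\lambda/5}.\tag{3}$$

Put $K=e^\lambda$ and let $P=P_F$ have norm at most $K$. By Lemma 2, one of $\|RP_k\|$ and $\|R(1-P_k)\|$ is at least $s_1/2$, and the other is at most $16K^2\eta s_1$. By continuity, which one is larger does not depend on $z$ in the segment. Say that $P$ has *label* $e=1$ at $a$ if the first is larger, and label $e=0$ otherwise.

Let $u,v$ be unit vectors with $Rv=s_1u$ and $R^*u=s_1v$. Then $\|(L_k-z)u\|$ and $\|(L_k-z)^*v\|$ are at most $\eta$, and
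$$\|P_ku-eu\|,\ \|P_k^*v-ev\|\le16K^2\eta.\tag{4}$$

### Step 4: neighbouring energies are coupled

Take $z=a+i$, and let $k<k'$ be $k_a,k_{a+1}$ in increasing order. Take the vector $u$ above for $k$, and the vector $v$ for $k'$. We claim that some term $w_j$ of $W$ satisfies
$$|\langle w_ju,v\rangle|\ge e^{-C_1\lambda}.\tag{5}$$

By (2), $\chi u$ is a quasimode of the model operator $\mathcal L$ with error $O(\eta_1)$, where $\eta_1=C_{x_1}(\eta+e^{-N\lambda})$. Let $\Pi$ project onto the degrees $p+q\le2\lambda$. Let $R^\perp$ be the resolvent of the compression of $\mathcal L$ to the remaining degrees. Then
$$(1-\Pi)\chi u=R^\perp(1-\Pi)\big[(z-\mathcal L)\chi u+V_0\Pi\chi u\big].$$
Define $\Phi y_{pq}=N\min((p+q-2\lambda)_+,\lambda)\,y_{pq}$. By (1) and the decay of the coefficients of $U$, the operator $e^\Phi V_0e^{-\Phi}$ is bounded independently of $a$. Hence $R^\perp$ and $e^\Phi R^\perp e^{-\Phi}$ have norm at most $2\lambda^{-2}$. It follows that
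$$\chi u=\sin^\gamma x\,e^{ik\theta}\,\mathsf P(\zeta,\bar\zeta)+O_{L^2}(\eta_1),\qquad\deg\mathsf P\le3\lambda.$$
The same holds for $v$, with a polynomial $\mathsf Q$.

We use the Remez inequality [BG]: the supremum of a polynomial of degree $D$ on the unit disc is at most $e^{CD}$ times its supremum on any subset of fixed positive area. Since $\|u\|=1$, it gives $c\le\sup|\mathsf P|\le e^{C\lambda}$. It then gives $|\mathsf P|\ge e^{-C\lambda}$ on three quarters of the disc $|\zeta|\le1/2$. The same is true of $\mathsf Q$. Therefore
$$\big|\langle\chi_0\bar{\mathsf P}\mathsf Qe^{i(k'-k)\theta}u,v\rangle\big|\ge e^{-C\lambda}-e^{C\lambda}\eta_1.$$
The coefficients of $\bar{\mathsf P}\mathsf Q$ are at most $e^{C\lambda}$. Expanding in monomials proves (5) when $N$ and $\tau$ are large.

### Step 5: conclusion

Apply Lemma 4 with (3)–(5). For large $\tau$ the probabilities are summable in $a$. So almost surely, for all large $a$, every $P_F$ of norm at most $e^{\sqrt a}$ has the same label at $a$ and at $a+1$.

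Suppose that $F$ contains all eigenvalues within $C_0+1$ of a large $a$, and that $\|P_F\|\le e^{\sqrt a}$. Then $(z-L_{k_a})^{-1}(1-P_{k_a})$ is holomorphic in $|z-a|\le\lambda/4$. By the maximum principle its norm there is at most $K$. So the label at $a$ is $1$, and hence so is the label at every larger integer.

By (4), $\|P_Fu\|\ge1/2$ for unit vectors $u$ in infinitely many different spaces $\mathcal H_k$. This contradicts the compactness of $P_F$.

Thus $\|P_F\|>e^{\sqrt a}$ for every such $F$. Together with (∗), this proves Theorem A for $d=3$. ∎

## 4. Theorem A in dimension at least four

### The construction

Put $n=d-2\ge2$. We work on $S^2\times(\mathbb R/2\pi\mathbb Z)^n$ with normalized measure, in the space of functions even in $x_3$. The eigenvalues are the integers $l(l+1)+|k|^2$.

Order $\mathbb Z^n$ by $\beta\cdot k$, where $\beta$ is a unit vector with $|\beta\cdot\xi|\ge c|\xi|^{-n}$ for all integer $\xi\ne0$. Put $\zeta=x_1+ix_2$ and $o=(1,0,0)\in S^2$.

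The even spherical harmonics $Y_{pq}$, $p,q\ge0$, have degree $p+q$ and weight $m=p-q$. Normalize them by $Y_{pq}(o)=1$. The Legendre recurrence and norm formula become
$$\zeta Y_{pq}=\frac{(2p+1)Y_{p+1,q}+2qY_{p,q-1}}{2(p+q)+1},\tag{6}$$
$$\nu_{pq}:=\|Y_{pq}\|^{-2}=\frac{2(p+q)+1}{4^{p+q}}\binom{2p}p\binom{2q}q\in\big[c,\ C\sqrt{p+q+1}\,\big].$$
For a large constant $\tau$, take
$$V_0=\tau\zeta^2,\qquad W=\sum_{\beta\cdot\xi>0,\ p,q\ge0}\omega_{\xi pq}\,e^{-|\xi|-p-q}\nu_{pq}^{1/2}Y_{pq}e^{i\xi\cdot\theta}.$$
This potential is almost surely real-analytic.

By (6), $\langle\zeta^2Y_{pq},Y_{p+1,q-1}\rangle\ne0$ for $q\ge1$. The induction in Lemma 3, with $y=0$, shows that $A=-\Delta_{S^2}+V_0$ has geometrically simple eigenvalues on even functions. Lemma 3 then gives the same for $L$.

Fix $\vartheta=1/(2n+3)$ and $0<\varepsilon<\vartheta/5$. For a large integer $a$, put
$$\lambda=\sqrt a,\qquad N_1=\lambda^{n-\varepsilon},\qquad N_2=\lambda^{n+\varepsilon}.$$

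**Proposition 5.** *Almost surely, for all large $a$, every finite $F$ with $a\in F$ and $a+1\notin F$ satisfies $\|P_F\|\ge e^{N_1/20}$.*

It suffices to prove this for the compression to $|\beta\cdot k|\le2\lambda$, and we work there. We first find a small test potential, depending on $a$, for which the projections are large. We then transfer the bound to the random potential.

### Step 1: counting

By the divisor bound, an eigenvalue $\mu$ has multiplicity $O(\mu^{n/2+o(1)})$. So for $\|W\|_\infty$ below any fixed bound, Lemma 1 gives
$$\|R(z)\|\le e^{N_2}\qquad(|z|\le2a,\ \operatorname{dist}(z,\mathbb Z)\ge1/2).\tag{7}$$

For $b\in\{a,a+1\}$, let $\mathcal K_b$ be the set of $k$ such that $b-|k|^2=l(l+1)$ for an integer $l\in[0.99\lambda,\lambda]$. Then
$$\#\mathcal K_b\ge\lambda^{n-1-\varepsilon}.\tag{8}$$

To see this, fix $k_3,\dots,k_n$ with sum of squares at most $a/1000$. We must solve $(2l+1)^2+4k_1^2+4k_2^2=D$ for a given $D\equiv1\pmod4$. Such a $D$ is a primitive sum of three squares, exactly one of which is odd. By Siegel's bound there are $\gg D^{1/2-o(1)}$ solutions.

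Duke and Schulze-Pillot [DS] proved that the representations of large, primitively represented integers by a positive ternary form equidistribute on its ellipsoid. So a positive proportion of the solutions have $2l+1\ge0.995\sqrt D$. Summing over $k_3,\dots,k_n$ gives (8).

### Step 2: the Green function at a point

The real function $\kappa_r=\sum_{p+q\le r}\nu_{pq}Y_{pq}$ reproduces evaluation at $o$ on even polynomials of degree at most $r$. Put
$$g(z)=\langle(z-A)^{-1}\kappa_{4\lambda},\kappa_{4\lambda}\rangle.$$
By (6), $g$ is real on the real axis.

**Lemma 6.** *For large $\lambda$, $0.99\lambda\le l\le\lambda$ and $0<\delta\le1$,*
$$g(l(l+1)+\delta)\ge(c\tau)^l\delta^{-l-1},$$
*where $c$ is an absolute constant.*

*Proof.* Put $z=l(l+1)+\delta$. Let $\pi$ project onto degree $l$, and let $R^\perp$ be the resolvent of $A$ compressed to the other degrees. The Schur formula reads
$$(z-A)^{-1}=R^\perp+(1+R^\perp V_0)\,\pi\Gamma\pi\,(1+V_0R^\perp),$$
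where $\Gamma=(\delta-\pi V_0\pi-\pi V_0R^\perp V_0\pi)^{-1}$. The first term contributes $O(\lambda^2)$ to $g$.

In the basis $Y_{pq}$, multiplication by $\zeta$ has norm at most $2$ on both $\ell^1$ and $\ell^\infty$. So $R^\perp=O(1/l)$ on both spaces. Consequently the coefficients of $\pi(1+V_0R^\perp)\kappa_{4\lambda}$ are $\nu_{pq}+O(\tau l^{-1/2})\ge c$. Likewise, for $p+q=l$,
$$\langle(1+R^\perp V_0)Y_{pq},\kappa_{4\lambda}\rangle=1+O(\tau/l).$$
It therefore suffices to show that the entries of $\Gamma$ are nonnegative and that one of them is large.

Expand $R^\perp$ in its Neumann series. In (6), all paths from $(p,q)$ to $(p+r,q-r)$ have the same product of numerators. The denominators depend only on the degrees visited. Hence
$$\pi V_0\pi+\pi V_0R^\perp V_0\pi=\sum_{r=1}^lc_rS^r,\qquad SY_{pq}=\frac{\tau(2p+1)2q}{(2l+1)^2}Y_{p+1,q-1},$$
where
$$c_r=\sum\ \prod_{j=0}^{2r-1}\frac{2l+1}{2l_j+1}\ \prod_{j=1}^{r-1}\frac1{z-l_{2j}(l_{2j}+1)}.$$
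This sum runs over walks $l_0=l,\dots,l_{2r}=l$ with steps $\pm1$ that avoid $l$ at interior times.

We have $c_1\ge2$. Since $l_j\ge l-\min(j,2r-j)$ and $r\le l$, the first product is at most $C^r$. Thus $|c_r|\le C^rl^{1-r}$, and $\sum_{r\ge2}|c_r|\le1$.

Write $\Gamma=\sum\gamma_rS^r$. Then $\gamma_0=1/\delta$ and $\delta\gamma_r=\sum_{j=1}^rc_j\gamma_{r-j}$. By induction, $\gamma_r\ge\gamma_{r-1}/\delta>0$. Finally, the only nonzero entry of $S^l$ is $\tau^l(2l)!/(2l+1)^{2l}\ge(c\tau)^l$. ∎

### Step 3: a test potential

We use the triangular half of a truncated point interaction, in the spirit of Livšic's triangular model:
$$W_*=\kappa_{8\lambda}(x)\sum_{\beta\cdot\xi>0,\ |\xi|\le4\lambda}e^{i\xi\cdot\theta}.$$
Note that $\|W_*\|_\infty\le\lambda^C$. Put
$$\rho=\tau^{-1/10},\qquad t_0=\tau^{-0.9\lambda},\qquad t_1=\tau^{-1.05\lambda},\qquad g_k=g(z-|k|^2).$$

**Lemma 7.** *For $t_1\le t\le t_0$ and $a+\rho\le z\le a+1-\rho$, the resolvent $R=(z-H-V_0-itW_*)^{-1}$ satisfies*
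$$s_2\le\tau^{3\lambda},\qquad s_1\ge\tfrac12\prod_{|k|\le2\lambda}\max(1,t|g_k|)-1.$$

*Proof.* Let $R_0=(z-H-V_0)^{-1}$. Lemma 1, applied in each $\mathcal H_k$, gives $\|R_0\|\le\mathsf M:=\tau^{1.12\lambda}$.

Let $\Pi$ project onto the modes with $p+q\le4\lambda$ and $|k|\le2\lambda$. The operator $V_0$ preserves $k$ and changes the degree by at most two. Also $|z-H|\ge\lambda^2$ when the degree or $|k|$ exceeds $2\lambda$. Iterating the resolvent identity $\lfloor\lambda\rfloor$ times therefore gives
$$\|R_0(1-\Pi)\|,\ \|(1-\Pi)R_0\|\le1.$$

Put $W'=W_*-\Pi W_*\Pi$ and $\Lambda=\mathsf M^{1/2}\Pi+1-\Pi$. Then $\|\Lambda^{-1}R_0\Lambda^{-1}\|\le3$ and $\|\Lambda W'\Lambda\|\le\lambda^C\mathsf M^{1/2}$. By a Neumann series, $R_1=(z-H-V_0-itW')^{-1}$ satisfies
$$\|R_1\|\le6\mathsf M,\qquad t\|R_1-R_0\|\le\lambda^Ct^2\mathsf M^{3/2}\le\lambda^C\tau^{-0.12\lambda}.$$

Let $\Theta$ send the $k$-th coordinate vector, for $|k|\le2\lambda$, to $\kappa_{4\lambda}e^{ik\cdot\theta}$. The reproducing property gives $\Pi W_*\Pi=\Theta J\Theta^*$, where $J$ is the strictly lower triangular matrix of ones. Moreover,
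$$\mathcal G:=\Theta^*R_1\Theta=\operatorname{diag}(g_k)+\mathcal E,$$
with $\mathcal E$ strictly lower triangular and $t\|\mathcal E\|\le\tau^{-0.1\lambda}$. The matrix $Z=1-it\mathcal GJ$ has determinant one, and
$$R=R_1+itR_1\Theta JZ^{-1}\Theta^*R_1,\qquad\Theta^*R\Theta=Z^{-1}\mathcal G.\tag{9}$$

Let $\mathbf 1$ be the column of ones and $\Sigma$ the upper shift matrix, so that $\mathbf 1\mathbf 1^{\top}-J=(1-\Sigma)^{-1}$. Consider the rank-one perturbation
$$Z'=Z+it\mathcal G\mathbf 1\mathbf 1^{\top}=(\mathcal D-\Sigma+it\mathcal E)(1-\Sigma)^{-1},\qquad\mathcal D=\operatorname{diag}(1+itg_k).$$
Since $g_k$ is real, $|1+itg_k|\ge\max(1,t|g_k|)$. The matrices have size $O(\lambda^n)$, so $\|(\mathcal D-\Sigma)^{-1}\|\le\lambda^C$. It follows that
$$\|Z'^{-1}\|\le\lambda^C,\qquad|\det Z'|\ge\tfrac12\prod_k\max(1,t|g_k|).$$
The difference $Z^{-1}-Z'^{-1}$ has rank at most one, so (9) gives $s_2\le\lambda^C\mathsf M^2$. Also, by (9),
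$$|\det Z'-1|=t\,|\mathbf 1^{\top}\Theta^*R\Theta\mathbf 1|\le\|R\|.$$
This gives the bound for $s_1$. ∎

We next find a path in the $(z,t)$-rectangle along which
$$s_1\ge e^{N_1}.\tag{10}$$
The path consists of three segments,
$$(z_-,t_1)\to(z_-,t_0)\to(z_+,t_0)\to(z_+,t_1),$$
where $z_-=a+\rho$ and $z_+\in[a+1-2\rho,\,a+1-\rho]$ is chosen below.

On the first two segments, Lemma 6 gives $tg_k\ge\tau^{0.03\lambda}$ for $k\in\mathcal K_a$. So (10) follows from (8) and Lemma 7.

For $k\in\mathcal K_{a+1}$, the principal part of $g_k$ at $a+1$ is a polynomial $\mathsf p_k$ in $y=1/(z-a-1)$, of degree at most $l+1$. By Lemma 6, its coefficient of $y^{l+1}$ is at least $(c\tau)^l$. For every $y_0\in\mathbb C$, the mean of $\log|y-y_0|$ over $[-1/\rho,-1/(2\rho)]$ is at least $\log(c/\rho)$. So we can choose $z_+$ with
$$\prod_{k\in\mathcal K_{a+1}}t_1|\mathsf p_k(y)|\ge\tau^{0.03\lambda\,\#\mathcal K_{a+1}}.$$

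By Lemma 1,
$$\|R_0(z)\|\le\tau^{1.01\lambda}\quad\text{on the circles }|z-a|=\tfrac12,\ \ |z-a-1|=\tfrac12.\tag{11}$$
Cauchy's formula now gives $t_1|g_k-\mathsf p_k|\le1$ at $z_+$. Hence $\max(1,t|g_k|)\ge t_1|\mathsf p_k|/2$ on the third segment, and (10) holds there too.

### Step 4: localized projections

Put
$$T=\lambda^{n-2\varepsilon},\qquad h(z)=e^{-T(z-a)^2},\qquad I=\{\mu\in\mathbb Z:|\mu-a|\le\lceil\lambda^{2\varepsilon}\rceil\}.$$
Integrate around $I$ along a rectangle whose vertical sides are at half-integers and whose horizontal sides are at height $\pm(\|V\|_\infty+1)$. On the vertical sides, the decay of $h$ outweighs (7). So for $\|W\|_\infty$ below any fixed bound, and for $a<z<a+1$,
$$\|h(L)P_I\|\le e^{CT},\qquad\|R(z)h(L)P_I-h(z)R(z)\|\le e^{CT}.\tag{12}$$

Fix $F\subset I$ with $a\in F$ and $a+1\notin F$. Put $X(W)=h(L)P_F$ and $Y(W)=h(L)P_{I\setminus F}$. We claim that
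$$\|X(itW_*)\|>e^{N_1/4}\quad\text{for some }t\in[t_1,t_0].\tag{13}$$

Otherwise $\|X\|,\|Y\|\le K:=2e^{N_1/4}$ along the path. By (10) and (12), along the path we also have
$$\|R(X+Y)\|\ge e^{-T}s_1/2.$$

For $t=t_1$, (11) gives $\|R\|\le2\tau^{1.01\lambda}$ on both circles. The function $R(z)Y$ is holomorphic inside the first circle, so $\|R(z_-)Y\|\le2K\tau^{1.01\lambda}$. Thus $\|RX\|>\|RY\|$ at the start of the path. In the same way, $\|RY\|>\|RX\|$ at its end.

At some point of the path the two norms are equal. There Lemma 2 gives
$$e^{-2T}s_1^2/4\le16K^2s_1s_2.$$
By Lemma 7 this implies $s_1\le e^{N_1/2+o(N_1)}$, which contradicts (10). This proves (13).

### Step 5: transfer to the random potential

By (13), there are unit vectors $e,e'$ such that $f(W)=\langle X(W)e,e'\rangle$ satisfies $|f(itW_*)|>e^{N_1/4}$. The spectrum does not depend on $W$. So $f$ is entire on the Banach space of coefficient sequences with norm
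$$\|W\|_{\mathcal B}=\sum|\omega_{\xi pq}|\,e^{-|\xi|/2-p-q}\nu_{pq}^{1/2}\|Y_{pq}\|_\infty.$$
This norm is almost surely finite.

We show that $f$ is close to a polynomial of degree much smaller than $N_1$. Conjugate by the diagonal operator $e^{-\sqrt\lambda\,\beta\cdot k}$. On our compression this changes operator norms by a factor of at most $e^{4\lambda^{3/2}}$. It fixes $H+V_0$ and multiplies the $\xi$-component of $W$ by $e^{-\sqrt\lambda\,\beta\cdot\xi}$. The Diophantine condition gives
$$|\xi|/2+\sqrt\lambda\,\beta\cdot\xi\ge c\lambda^{1/(2n+2)}\ge\lambda^\vartheta.$$
So if $\|W\|_{\mathcal B}\le e^{\lambda^\vartheta}$, the conjugated $W$ has supremum at most one. Integrating over circles of radius $1/2$ and using (7), we get $|f(W)|\le e^{2N_2}$ on this ball.

Let $f_D$ be the Taylor polynomial of $f$ of degree $D=\lceil6N_2\lambda^{-\vartheta}\rceil$. Cauchy's estimates give
$$|f-f_D|\le1\qquad\text{when }\|W\|_{\mathcal B}\le e^{\lambda^\vartheta/2}.\tag{14}$$

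The coefficient vector $\omega_*$ of $itW_*$ has $\ell^2$-norm at most $t_0\lambda^Ce^{12\lambda}\le1$. A holomorphic polynomial in Gaussian variables satisfies $|f_D(\omega_*)|\le e^{|\omega_*|^2/2}\|f_D\|_2$. Hence $\|f_D\|_2\ge e^{N_1/5}$.

The Carbery–Wright inequality [CW, Theorem 8] states that
$$\mathbb P\big(|f_D|\le\delta\|f_D\|_2\big)\le CD\,\delta^{1/D}.$$
Its constant does not depend on the number of variables, so it passes to infinitely many. It gives
$$\mathbb P\big(|f_D|\le2e^{N_1/10}\big)\le\lambda^C\exp(-c\lambda^{\vartheta-2\varepsilon}).$$

There are at most $\exp(C\lambda^{2\varepsilon})$ sets $F\subset I$, and $\vartheta>5\varepsilon$. By Borel–Cantelli and (14), almost surely $\|h(L)P_F\|\ge e^{N_1/10}$ for all large $a$ and all these sets.

For a general $F$ as in Proposition 5, we have $h(L)P_{F\cap I}=P_F\,h(L)P_I$. So (12) gives $\|P_F\|\ge e^{N_1/10-CT}$, which proves the proposition. ∎

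### Step 6: conclusion

The choice of $\tau$ did not depend on $\varepsilon$. Letting $\varepsilon\to0$ along a sequence gives the assertion of Theorem A about $S^2\times\mathbb T^n$.

For the other assertions, let $M$ be the quotient of $S^2\times\mathbb R^n$ in which translation by $2\pi$ in $\theta_1$ is accompanied by the reflection $x_3\mapsto-x_3$. The other periods are unchanged. The potential $V$ descends to $M$.

The even functions on $M$ form exactly the space studied above, so the bound for $S_E$ follows. The odd functions are antiperiodic in $\theta_1$, so their eigenvalues lie in $\frac14+\mathbb Z$. Every integer eigenvalue on $M$ is therefore geometrically simple. As in (∗), the partial sums of a basis with parentheses would act on even functions as uniformly bounded projections $P_{F_j}$ with $\max F_j\to\infty$. Proposition 5 rules this out. ∎

## 5. Proof of Corollary B

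Let $\varphi$ be holomorphic near the half-strip $\operatorname{Re}z\ge-\frac12$, $|\operatorname{Im}z|\le\|V\|_\infty+1$. Suppose $|1/\varphi(z)|\le Ce^{C|z|^\alpha}$ there, with $0<\alpha<d/2-1$. Put
$$T=E^{(d-3)/2},\qquad\chi(z)=\sqrt{T/\pi}\int_{-\infty}^{2E}e^{-T(z-y)^2}dy.$$
In the half-strip, $|\chi|\le e^{CT}$. Moreover $|1-\chi|\le e^{-cTE^2}$ for $\operatorname{Re}z\le E+1$, and $|\chi|\le e^{-cTE^2}$ for $\operatorname{Re}z\ge3E$.

By Weyl's law, there are $E'\in[E,E+1]$ and $E''\in[3E,3E+1]$ at distance at least $cE^{-d/2}$ from the spectrum. On the vertical segments through these points, Lemma 1 gives $\log\|R\|\le CE^{d/2}\log E=o(TE^2)$. Contour integration yields
$$\|(1-\chi)(L)S_{E'}\|\le\tfrac12,\qquad\|(\chi/\varphi)(L)S_{E''}\|\le e^{CT+CE^\alpha}.$$
Therefore
$$\|S_E\|\le2\|\chi(L)S_E\|\le2e^{CT+CE^\alpha}\|\varphi(L)S_E\|.$$
By Theorem A, $\|\varphi(L)S_E\|\to\infty$.

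Taking $\varphi=e^{-t(z+1)^\alpha}$ proves part 2. Part 3 follows from the case $\alpha=1$ and the uniform boundedness principle.

For part 1, take $\varphi=(z+1)^{-2d}$. By elliptic regularity, $(L+1)^{-d}$ maps $L^1\to L^2$ and $L^2\to L^\infty$. So $\|S_E\|_{L^\infty\to L^1}\to\infty$, while $\|S_E^0\|_{L^\infty\to L^1}$ stays bounded. Every $L^p\to L^q$ norm dominates this one up to a constant. ∎

## 6. Proof of Theorem C

Let $s\ge5$ and $Q(\mathbf n)=\sum_{j=1}^s\alpha_jn_j^2$ for $\mathbf n\in\mathbb N^s$. We need the following standard consequence of the circle method.

**Lemma 8.** *For almost every $\alpha\in[1,2]^s$, $\operatorname{dist}(E,Q(\mathbb N^s))=o(E^{-1/5})$ as $E\to\infty$.*

*Proof.* We may assume $s=5$. Fix nonnegative functions $\psi\in C_c^\infty(0,4)$, positive on $[1/5,3]$, and $\chi\in C_c^\infty(-1,1)$, positive at $0$. For dyadic $N$, put $\delta=N^{-0.45}$ and $S(t)=\sum_n\psi(n/N)e^{itn^2}$. For $E\in[N^2,4N^2]$,
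$$\sum_{\mathbf n}\chi\Big(\frac{Q(\mathbf n)-E}\delta\Big)\prod_j\psi(n_j/N)=\frac\delta{2\pi}\int\hat\chi(\delta t)e^{-itE}\prod_jS(\alpha_jt)\,dt.$$
By Poisson summation, the range $|t|\le c/N$ contributes the corresponding integral over $\mathbb R^5$, up to $O(1)$. That integral is at least $c\delta N^3=cN^{2.55}$.

For $|t|>c/N$, expanding the square gives $\int_1^2|S(\alpha t)|^2d\alpha\le CN\log N$. So the remaining range has a majorant, independent of $E$, whose mean over $\alpha$ is $O((N\log N)^{5/2})$. Markov's inequality and Borel–Cantelli finish the proof. ∎

We take $M=X\times Y$ in one of two ways.

* **Torus.** Here $X=\mathbb T^2$ and $Y=\prod_j\mathbb R/2\pi\alpha_j^{-1/2}\mathbb Z$. The weights $k$ and $m$ are the frequencies on $Y$ and on $X$, each ordered lexicographically.
* **Domain.** Here $X$ is the unit ball of $\mathbb C^2$ and $Y=\prod_j(0,\pi\alpha_j^{-1/2})$. The weights $k,m$ are the two angular frequencies on $\mathbb C^2$.

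The eigenvalues of the ball are the squares of the positive zeros of the Bessel functions $J_{l+1}$. These zeros are all distinct by Siegel's theorem [Wa, §15.28]. Such an eigenspace contains each weight with $|k|+|m|\le l$ and $k+m\equiv l\pmod2$ exactly once.

Choose $\alpha$ as in Lemma 8. In the domain case, require also that every eigenvalue of $M$ determines its eigenvalue on $X$ and its vector $\mathbf n$. This excludes only a null set.

Let $\varphi_j$ list the exponentials on $\mathbb T^2$, respectively the monomials in $z,\bar z$, by increasing degree. Take for $V_0$ a Gaussian series in those $e^{-j}\varphi_j$ that have weight $(0,m)$ with $m>0$. By Lemma 3 with $m$ in place of $k$, we may fix an arbitrarily small $V_0$ such that every $L_k$ has geometrically simple eigenvalues.

Put $k^\pm=\pm\mathbf n$ in the torus case and $k^\pm=\pm1$ in the domain case. The multiplicities on $X$ are unbounded. So for every $r$ there is an eigenvalue $\nu_r$ of $X$ such that, for all $\mathbf n\in\mathbb N^s$, both $L_{k^-}$ and $L_{k^+}$ have a Jordan block of size at least $r$ at $\nu_r+Q(\mathbf n)$. The root vectors are products of an eigenfunction on $Y$ with analytic root vectors on $X$. The latter do not depend on $\mathbf n$.

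Let $\psi_{\mathbf r}$ be the exponentials, respectively the products of cosines, on $Y$. Let $W$ be the Gaussian series in those functions $e^{-j}\rho(|\mathbf r|)\varphi_j\psi_{\mathbf r}$ that have positive $k$-weight. The decreasing function $0<\rho\le1$ is chosen below. Lemma 3 applies to $L$.

Suppose $\mu=\nu_{r'}+Q(\mathbf n)$ with $r'\le r$, and $\mu'=\nu_r+Q(\mathbf n')$, where $0<\mu'-\mu\le\mu^{-1/5}$. Let $u$ be a unit eigenvector for $\mu$ in the sector $k^-$ belonging to $\mathbf n$. The Jordan block at $\mu'$, in the sector $k^+$ belonging to $\mathbf n'$, provides a unit adjoint root vector $v$ with
$$\|(L_{k^+}-\mu)^*v\|\le C_r\mu^{-r/5}.$$
For $\mathbf r=\mathbf n+\mathbf n'$, the integral over $Y$ in $\langle\varphi_j\psi_{\mathbf r}u,v\rangle$ has modulus $1$ or $2^{-s}$. The factors on $X$ lie in finite-dimensional spaces of analytic functions that depend only on $r$. By compactness, some term $w$ of $W$ satisfies
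$$|\langle wu,v\rangle|\ge c_r\,\rho(3\sqrt\mu).$$

Choose a rapidly increasing sequence $E_r$ such that the following hold for $\mu\ge E_r$:

* $C_r\mu^{-r/5}\le\mu^{-r/6}$ and $c_r\ge1/\mu$;
* $\nu_r+Q(\mathbb N^s)$ meets $[\mu+\frac12\mu^{-1/5},\,\mu+\mu^{-1/5}]$.

Put $r(\mu)=r$ on $[E_r,E_{r+1})$. Define $\rho(3\sqrt\mu)=\mu^{-r(\mu)/15}$ for $\mu\ge E_1$, and $\rho=1$ before that. Then $\rho$ decays faster than every power. So $W$ is almost surely smooth, and it lies in any given neighbourhood of $0$ with positive probability.

Choose inductively $\mu_{j+1}\in\nu_{r(\mu_j)}+Q(\mathbb N^s)$ with
$$\tfrac12\mu_j^{-1/5}\le\mu_{j+1}-\mu_j\le\mu_j^{-1/5}.$$
Apply Lemma 4 with $\eta'=0$ and $K=\mu_j$. Consider the event that $\|P_F\|\le\mu_j$ for some $F$ containing exactly one of $\mu_j,\mu_{j+1}$. Its probability is at most $128\mu_j^{6-r(\mu_j)/5}$, which is summable in $j$.

Hence, almost surely, for all large $j$ every finite $F$ containing $\mu_j$ satisfies $\|P_F\|>\mu_j$. By (∗), there is no basis with parentheses. The dimensions are $s+2\ge7$ for the torus and $s+4\ge9$ for the domain. ∎

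## References

[A] M. S. Agranovich, On series with respect to root vectors of operators associated with forms having symmetric principal part, *Funct. Anal. Appl.* 28 (1994), 151–167.

[AM] M. S. Agranovich, A. S. Markus, On spectral properties of elliptic pseudo-differential operators far from self-adjoint ones, *Z. Anal. Anwendungen* 8 (1989), 237–260.

[BG] Yu. Brudnyi, M. Ganzburg, On an extremal problem for polynomials in $n$ variables, *Math. USSR Izv.* 7 (1973).

[CW] A. Carbery, J. Wright, Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\mathbb R^n$, *Math. Res. Lett.* 8 (2001).

[DM1] P. Djakov, B. Mityagin, Equiconvergence of spectral decompositions of Hill–Schrödinger operators, arXiv:1110.6696.

[DM2] P. Djakov, B. Mityagin, Divergence of spectral decompositions of Hill operators with two exponential term potentials, arXiv:1210.3907.

[DS] W. Duke, R. Schulze-Pillot, Representation of integers by positive ternary quadratic forms and equidistribution of lattice points on ellipsoids, *Invent. Math.* 99 (1990), 49–57.

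[GU] V. Guillemin, A. Uribe, Spectral properties of a certain class of complex potentials, *Trans. Amer. Math. Soc.* 279 (1983).

[HS] M. Hager, J. Sjöstrand, Eigenvalue asymptotics for randomly perturbed non-selfadjoint operators, *Math. Ann.* 342 (2008).

[Mak] A. S. Makin, Spectral analysis of a boundary value problem for the Schrödinger operator with complex potential, *Differ. Equ.* 30 (1994), 1903–1912.

[Mar] A. S. Markus, *Introduction to the Spectral Theory of Polynomial Operator Pencils*, AMS, 1988.

[MS] B. Mityagin, P. Siegl, Riesz property in the case of multiple eigenvalues, arXiv:2605.04659.

[MoS] A. K. Motovilov, A. A. Shkalikov, Preserving of the unconditional basis property under non-self-adjoint perturbations of self-adjoint operators, arXiv:1801.09789.

[S] A. A. Shkalikov, Perturbations of self-adjoint and normal operators with discrete spectrum, *Russian Math. Surveys* 71 (2016).

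[Wa] G. N. Watson, *A Treatise on the Theory of Bessel Functions*, 2nd ed., Cambridge, 1944.

[Wü] A. Wünsche, Generalized Zernike or disc polynomials, *J. Comput. Appl. Math.* 174 (2005).
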